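# Breaking the Quadratic Barrier for Tree Inclusion and One-Sided Tree Edit Distance

Claude

*Autonomous unpublished manuscript*

## Abstract

The unweighted tree edit distance between two ordered trees with $n\ge m$ nodes is at least $n-m$. Equality holds exactly when the smaller tree can be obtained from the larger one by deleting nodes, and deciding this is the classical *ordered tree inclusion* problem. It has an $O(nm)$ time algorithm [Kilpeläinen and Mannila, 1995], and the best established worst-case bound is smaller only by a logarithmic factor [Bille and Gørtz, 2011].

In this paper, we break the quadratic barrier by solving tree inclusion in $\tilde O(nm^{1-\varepsilon})$ expected time for a constant $\varepsilon>0$. We then extend the speed-up to tree edit distance itself. If the distance is $n-m+q$, we compute it exactly in $\tilde O(nm^{1-\kappa}(q+1)^{O(1)})$ expected time for a constant $\kappa>0$. This is truly subquadratic for every $q$ up to a small power of $n$, even when the distance is linear in $n$.

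Both algorithms are combinatorial and always correct. They rest on two structural lemmas, which bound the number of parts of the smaller tree that can compete for one position of the larger tree.

## 1 Introduction

### 1.1 Overview

The *tree edit distance* $\mathsf{ed}(P,T)$ is the least number of node deletions, insertions and relabelings that turn one rooted ordered labeled tree into another. Let $|P|=m\le n=|T|$. We call
$$\mathsf{ed}(P,T)-(n-m)\ \ge 0$$
the *excess*. It is small when $P$ is nearly contained in $T$, so that almost all edits are deletions on one side. A short query compared with a long structured document is a typical example.

For strings this regime is well understood. Excess zero is the subsequence problem, and excess $q$ can be handled in $O(n(q+1))$ time [WMMM90, BR96]. For trees, even excess zero has been stuck at essentially quadratic time. This case is the *ordered tree inclusion* problem, which goes back to Knuth [Knu69, Exercise 2.3.2-22].

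**Previous results.** Table 1 lists the main worst-case bounds for tree inclusion. Here $\lambda$ is the number of leaves of $P$.

| Runtime | Authors | Year |
|---|---|---|
| $O(nm)$ | Kilpeläinen and Mannila [KM95] | 1995 |
| $O(n\lambda)$ | W. Chen [Che98] | 1998 |
| $O(nm/\log n+n\log n)$ | Bille and Gørtz [BG11] | 2011 |
| $\tilde O(nm^{1-\varepsilon})$ | **This paper** | |

*Table 1: Tree inclusion algorithms. $\tilde O$ hides factors polylogarithmic in $n$.*

Y. Chen and Y. Chen have announced an $O(n\log h)$ bound, where $h$ is the height of $P$ [CC15]. We have not verified that claim, and the analysis of an earlier algorithm of theirs [CC06] was refuted by Cheng and Wang [CW07]. We do not use it, and it does not address positive excess.

For general tree edit distance, Mao [Mao21] broke the cubic barrier, and Nogler et al. [NPS+25] reached $\tilde O(n^{(3+\omega)/2})$ time, where $\omega$ is the matrix multiplication exponent. A distance bounded by $k$ can be computed in $\tilde O(nk^2)$ time [AJ21] or in $\tilde O(n+k^6)$ time [KS25]. Since $k\ge n-m$, none of these bounds is subquadratic when, say, $m=n/2$.

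### 1.2 Main result

Our main results are the following.

**Theorem 1.1.** *There is a constant $\varepsilon>0$ and a Las Vegas algorithm that decides whether $P$ is included in $T$, and lists all minimal subtrees of $T$ that include $P$, in expected time $O(nm^{1-\varepsilon}\log^3 n)$.*

**Theorem 1.2.** *There is a constant $\kappa>0$ and a Las Vegas algorithm that computes $\mathsf{ed}(P,T)$ in expected time $\tilde O(nm^{1-\kappa}(q+1)^{O(1)})$, where $q$ is the excess. The algorithm need not know $q$.*

Thus, for some $\delta>0$, tree edit distance takes $O(n^{2-\delta})$ expected time whenever the excess is at most $n^\delta$. Some restriction on the excess is necessary, because string edit distance needs $n^{2-o(1)}$ time under the Strong Exponential Time Hypothesis (SETH) [BI18].

The constants $\varepsilon$ and $\kappa$ given by our proofs are very small. For small degrees a short argument gives much more.

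**Theorem 1.3.** *If every node of $P$ has at most three children, then inclusion in an arbitrary tree $T$ can be decided deterministically in $O(n^{\log_2 3})=O(n^{1.585})$ time.*

These theorems do not improve the worst-case exponent of unrestricted tree edit distance. They also leave open Mao's question of an $\tilde O(n+k^c)$ algorithm with $c<3$.

### 1.3 Related research

Tree edit distance has recently been approximated within subpolynomial factors in linear time [HKNS26]. A multiplicative approximation of a distance near $n-m$ does not reveal whether the excess is zero. For the unordered variant of inclusion, which is NP-hard, and for other related problems, see Bille's survey [Bil05].

### 1.4 Technique overview

**Evaluating one subtree last.** The quadratic algorithm looks for every subtree of $P$ everywhere in $T$. Suppose instead that we know where all parts of $P$ occur, except for one subtree $W$. Then we only need to look for $W$ in the room that the other parts leave, and we can stop at the first hit. We prove that these search regions are disjoint for disjoint choices of $W$. A random choice among constantly many large subtrees therefore has a small search region. This saves a constant fraction of the work at each level of a recursion. The effect resembles the gain from random evaluation order in game trees [SW86].

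**A search with few tests.** The saving is only a constant factor, so we cannot afford the $\log n$ tests of a binary search. We select tests by random pivoting, as in Hoare's selection algorithm, over the pairs (subtree, position) that are still undecided. A subtree of size $m/R$ then pays for only $(\log R)^{O(1)}$ tests.

**An optimistic model.** For positive excess, we pretend that a small subtree with no exact occurrence can be placed at cost $1$. We compute its true cost only where an optimal solution might rely on this pretence. A potential function shows that each point of $T$ is involved for only $O(q^3)$ subtrees per round, and $q+1$ rounds suffice.

We use several known ideas: the greedy exchange arguments of [KM95], the minimal ("deep") occurrences of [BG11], the bi-order notation of [Mao21], and arrays of extremal positions indexed by cost [Ukk85, LV88].

### 1.5 Organization

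Section 2 fixes notation, and Section 3 reviews the quadratic dynamic program. Section 4 proves Theorems 1.3 and 1.1. Section 5 proves Theorem 1.2. Section 6 discusses open problems.

## 2 Preliminaries

### 2.1 Tree edit distance related definitions

We write $F_1+F_2$ for the concatenation of two forests, $v(F)$ for the tree whose root $v$ has the trees of $F$ as children, and $\mathsf{sub}(u)$ for the subtree of $u$. Let $\delta(v,u)$ be $0$ if $v$ and $u$ have the same label and $1$ otherwise.

A *mapping* between two forests is a partial bijection between their nodes that preserves ancestry and left-to-right order in both directions. The edit distance is the minimum, over all mappings, of the number of unmapped nodes plus the number of mapped pairs with different labels [Tai79].

The *bi-order traversal* of $T$ records each node once on entering it and once on leaving it. Let $\mathsf l(u)$ be the first position of $u$, and let $\mathsf r(u)$ be one plus its second position.

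A *window* is an interval $I=[x,y)$ with $1\le x\le y\le 2n+1$. Its *positions* are $x,\dots,y-1$, its *points* are $x,\dots,y$, and $|I|=y-x$. The *span* of $u$ is $[\mathsf l(u),\mathsf r(u))$, and its *interior* is $\mathsf{int}(u)=[\mathsf l(u)+1,\mathsf r(u)-1)$. The forest $T[I]$ consists of the nodes whose spans lie in $I$.

**Definition 2.1 (Cost).** For a forest $F$, let $c(F,I)$ be the minimum, over mappings between $F$ and $T[I]$, of twice the number of unmapped nodes of $F$ plus the number of mapped pairs with different labels.

The excess equals $c(P,[1,2n+1))$, and $F$ is included in $T[I]$ exactly when $c(F,I)=0$. Enlarging $I$ never increases the cost. We have $c(\emptyset,I)=0$ and
$$c(F_1+F_2,[x,y))=\min_{x\le z\le y}\big\{c(F_1,[x,z))+c(F_2,[z,y))\big\},\tag{1}$$
$$c(v(F),I)=\min\Big\{2+c(F,I),\ \min_{u\in T[I]}\big\{\delta(v,u)+c(F,\mathsf{int}(u))\big\}\Big\}.\tag{2}$$

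### 2.2 Occurrences

An *occurrence* of a tree $F$ is the span of a node $u$ such that $F$ is included in $\mathsf{sub}(u)$. It is *minimal* if it contains no other occurrence. Minimal occurrences are disjoint. Let $\mathrm{Occ}(F,I)$ be the sorted list of minimal occurrences contained in $I$.

The earliest-ending occurrence in $I$ is minimal. We can find it *by doubling*, that is, by calling $\mathrm{Occ}$ on prefixes of $I$ of lengths $1,2,4,\dots$. These prefixes have total length $O(d)$, where $d$ is the length of the shortest prefix containing an occurrence, or $d=|I|$ if there is none. The latest-starting occurrence is found symmetrically.

## 3 Review of previous algorithms

The classical approach tabulates every subtree from every starting point. We record a version with errors for later use.

**Lemma 3.1.** *Given a tree $F$, a window $I$ and $q\ge0$, the values*
$$N(F,x,e)=\min\{y\text{ a point of }I:\ y\ge x,\ c(F,[x,y))\le e\}$$
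*for all points $x$ of $I$ and all $0\le e\le q$ can be computed in $O(|F|(|I|+1)(q+1)^2)$ time. The same holds for the mirrored values.*

*Proof.* Undefined values are $\infty$, and $N(\emptyset,x,e)=x$. By (1),
$$N(F_1+F_2,x,e)=\min_{i}N(F_2,N(F_1,x,i),e-i).$$
By (2), $N(v(F),x,e)$ is the smaller of $N(F,x,e-2)$ and the least $\mathsf r(u)$ over nodes $u\in T[I]$ with $\mathsf l(u)\ge x$ and $N(F,\mathsf l(u)+1,e-\delta(v,u))\le \mathsf r(u)-1$. The latter is a suffix minimum. We apply these rules $O(|F|)$ times. ∎

**Limitation.** A table over all starting points cannot be made subquadratic, even for strings and $q=0$. It would solve episode matching, which needs $(nm)^{1-o(1)}$ time under SETH [BGM+22]. A faster algorithm must decide adaptively which subtrees to examine at which positions.

## 4 Our algorithm for tree inclusion

### 4.1 A simple algorithm for small degrees

*Proof of Theorem 1.3.* Let $F$ consist of at most three consecutive sibling subtrees of $P$. We test whether $F$ is included in $\mathsf{sub}(u)$.

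If $F=v(F')$ is a single tree and $\delta(v,u)=0$, replace $F$ by $F'$. In either case it remains to include $F$ in the children of $u$. If $F$ is empty we accept, and otherwise, if $u$ is a leaf, we reject.

Let $h$ be a child of $u$ with the largest subtree. For each child to the left of $h$, from left to right, remove from $F$ the longest prefix of trees that this child's subtree includes. There are at most four possible lengths, so two recursive tests suffice. Remove suffixes symmetrically on the right, and test the remainder against $h$. This greedy rule is correct because each tree of $F$ must be placed inside a single child's subtree, in order.

The number of tests satisfies $V(u)\le 1+V(h)+2\sum_{u'\ne h}V(u')$, where the sum is over the other children. For $\alpha=\log_2 3$ and $a\ge b\ge 0$ we have $(a+b)^\alpha\ge a^\alpha+2b^\alpha$. Induction gives $V(u)\le|\mathsf{sub}(u)|^\alpha$. ∎

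For arbitrary degrees we prove the following statement, which implies Theorem 1.1.

**Theorem 4.1.** *There are constants $\beta=1-\varepsilon\in[1/2,1)$ and $c_0$ such that the following holds with $\Lambda=c_0\log^3 n$. For every subtree $F$ of $P$ and every nonempty window $I$, the list $\mathrm{Occ}(F,I)$ can be computed in expected time at most $\Lambda|I||F|^\beta$.*

### 4.2 Passes

Fix a tree $F$ and a proper subtree $W$. The *side trees* are the subtrees that hang off the path from the root of $F$ to the root of $W$.

A *component* of a set of positions is a maximal interval in it. We use three operations on such sets, each applied separately to every component $K$.

- $\mathrm{match}(v)$ keeps only the interiors of the maximal nodes of $T[K]$ that have the label of $v$.
- $\mathrm{left}(G)$ keeps the part of $K$ after the earliest-ending occurrence of $G$ in $K$. It keeps nothing if there is no such occurrence.
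- $\mathrm{right}(G)$ is the mirror image of $\mathrm{left}(G)$.

Each operation is monotone under set inclusion. Each removes at least one position from every component.

The *pass* for $(F,W)$ goes down the path. At each proper ancestor $v$ of $W$ it applies $\mathrm{match}(v)$. It then applies $\mathrm{left}(G)$ to the side trees at $v$ on the left of the path, from left to right, and $\mathrm{right}(G)$ to those on the right, from right to left.

For a fixed starting point $x$, let $X_i(y)$ be the set obtained from $[x,y)$ after $i$ operations. Let $X(y)$ be the final set, written $X^W(y)$ when $W$ varies. These sets grow with $y$.

**Lemma 4.2.** *The window $[x,y)$ contains an occurrence of $F$ if and only if $X(y)$ contains an occurrence of $W$.*

*Proof.* We claim that at every stage, $F$ is included in $T[x,y)$ if and only if the unprocessed part of $F$ is included in $T[K]$ for some component $K$. A first or last tree may always be placed greedily, which justifies $\mathrm{left}$ and $\mathrm{right}$. The image of a root may always be raised to a maximal node with the same label, which justifies $\mathrm{match}$. Interiors of disjoint nodes are never adjacent, so they form separate components. ∎

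Let $S^W(y)$ consist of the positions of $X^W(y)$ up to and including the last position of the earliest-ending occurrence of $W$ in $X^W(y)$. If there is no occurrence, let $S^W(y)=X^W(y)$.

**Lemma 4.3 (Disjoint search regions).** *If $W$ and $W'$ are disjoint subtrees of $F$, then $S^W(y)\cap S^{W'}(y)=\emptyset$.*

*Proof.* Say that $W$ is to the left of $W'$. Let $v$ be their lowest common ancestor, and let $G$ be the child subtree of $v$ that contains $W$. The two passes agree up to and including $\mathrm{match}(v)$.

Suppose that $z\in X^W(y)\cap X^{W'}(y)$, and let $K$ be the component containing $z$ just after $\mathrm{match}(v)$. The pass for $W$ trims $K$ by the siblings of $G$ to a window $[a,b)$, which contains $z$. The pass for $W'$ trims $K$ by the same left siblings and then applies $\mathrm{left}(G)$. Since $z$ survives, $[a,z)$ contains an occurrence of $G$.

If $G=W$, this is an occurrence of $W$ in $X^W(y)$ that ends before $z$. Otherwise we get such an occurrence from Lemma 4.2, applied to $(G,W)$ and $[a,z)$, together with monotonicity. Hence $z\notin S^W(y)$. ∎

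### 4.3 Main algorithm

We prove Theorem 4.1 by induction on $|F|$. In the rest of Section 4 we write $m=|F|$. If $m=1$, one scan of $I$ suffices. If $|I|<2m$, the answer is empty.

Otherwise we choose a proper subtree $W$ and a threshold $\theta\le m/2$. A side tree is *large* if it has more than $\theta$ nodes, and *small* otherwise. We compute $\mathrm{Occ}(G,I)$ recursively for every large side tree $G$. Small side trees are examined only through the following lemma, proved in Section 4.4.

**Lemma 4.4 (Threshold search).** *Let $[x,x+\ell)\subseteq I$ with $\ell\ge2m$. Let $\Pi$ be a property of sets of positions that fails for $\emptyset$, is inherited by supersets, and can be tested in $O(\ell\log n)$ time. We can find the least $y\le x+\ell$ such that $X(y)$ satisfies $\Pi$, together with $X(y-1)$ and $X(y)$. If no such $y$ exists, we report this and return $X(x+\ell)$.*

*The recursive calls take expected time $O(\Lambda\ell\,\theta^\beta\log(m/\theta))$, with an absolute hidden constant. If $m/\theta$ is a constant, the remaining work takes expected time $O(\ell\log^3 n)$.*

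#### 4.3.1 Phases

We find the minimal occurrences of $F$ from left to right. A phase starts at a point $x$, which is the beginning of $I$ or the end of the previous occurrence. It examines the windows $[x,x+\ell)$ for $\ell=2m,4m,\dots$, clipped at the end of $I$, until one contains an occurrence or $I$ is exhausted. We stop when fewer than $2m$ positions remain.

These *phase windows* have total length at most $4|I|$. They depend only on $F$ and $I$, and not on $W$ or on any random choice.

Let $y^*$ be the end of the earliest-ending occurrence of $F$ that starts at or after $x$, with $y^*=\infty$ if there is none. In each phase window we must find $y^*$ or establish that $y^*>x+\ell$.

#### 4.3.2 Choosing the subtree

Let $K\ge J\ge 2^{10}$ be constants fixed below. Consider the minimal subtrees of $F$ with more than $m/J$ nodes. They are disjoint.

**Case A: there are fewer than $2^{10}$ of them.** Set $\theta=m/J$. Every node of $F$ lies on the path from the root to one of their roots, or in a subtree of size at most $\theta$ hanging off such a path. One of these paths therefore accounts for at least $m/2^{10}$ nodes.

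Extend this path to a leaf $W$. The large side trees have at most $(1-2^{-10})m$ nodes in total. We list the occurrences of $W$ directly. By Lemma 4.2, each phase window then needs one threshold search, for the property "contains a listed occurrence of $W$".

**Case B: there are at least $2^{10}$ of them.** Fix $2^{10}$ of them as *candidates*, and choose $W$ among them with probability proportional to $1/|W|$. Set $\theta=m/K$. Process each phase window as follows, with $B=\ell/32$.

1. Search for the least $y_1$ with $|X(y_1)|>B$. If there is none, put $y_1=x+\ell+1$.
2. Call $\mathrm{Occ}(W,\cdot)$ on the components of $X(y_1-1)$. If an occurrence is found, obtain $y^*$ by a search for the property "contains one of these occurrences", and stop. If none is found and $y_1>x+\ell$, report $y^*>x+\ell$ and stop.
3. Call $\mathrm{Occ}(W,\cdot)$ on the components of the set of the first $\lfloor B\rfloor$ positions of $X(y_1)$. If an occurrence is found, report $y^*=y_1$ and stop.
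4. Compute $\mathrm{Occ}(W,[x,x+\ell))$, and finish with a search as in Case A.

Correctness follows from Lemma 4.2 and the monotonicity of $X(y)$.

**Lemma 4.5.** *In a fixed phase window, at most $64$ candidates would reach step 4.*

*Proof.* If step 4 is reached, then $y_1\le x+\ell$ and $y^*\ge y_1$. If $y^*=y_1$, the failure of step 3 gives $|S^W(y^*)|>B$. If $y^*>y_1$, put $y^\circ=\min(y^*-1,x+\ell)$. Then $S^W(y^\circ)=X^W(y^\circ)\supseteq X^W(y_1)$, which again has more than $B$ positions.

The points $y^*$ and $y^\circ$ do not depend on $W$. By Lemma 4.3, each of the two possibilities holds for at most $\ell/B=32$ candidates. ∎

#### 4.3.3 Total running time

We measure the expected cost of recursive calls in units of $\Lambda|I|m^\beta$. By Lemma 4.4, all searches together cost at most $CR^{-1/2}\log R$ units, where $R=m/\theta$ and $C$ is an absolute constant. Every tree $G$ with more than $\theta$ nodes satisfies $|G|^\beta\le\theta^{-\varepsilon}|G|$.

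Choose $J$, then $K$, then $\varepsilon\in(0,1/2]$ so that
$$CJ^{-1/2}\log J\le 2^{-12},\qquad CK^{-1/2}\log K\le\frac1{8J},\qquad K^\varepsilon\le1+\frac1{4J}.$$

In Case A the cost is at most $J^\varepsilon(1-2^{-10})+2^{-12}\le 1-\frac1{8J}$ units.

In Case B, let $Z$ be the sum of $1/|W|$ over the candidates, so that $\mathbb E|W|=2^{10}/Z$. Steps 2 and 3 examine at most $2B$ positions, and step 4 examines $\ell$. By Lemma 4.5, the calls for $W$ in one phase window have expected cost at most
$$\Lambda\theta^{-\varepsilon}\cdot\frac{2^{10}\cdot 2B+64\ell}{Z}=\Lambda\theta^{-\varepsilon}\cdot\frac{\ell}{8}\,\mathbb E|W|.$$
Summed over all phase windows, this is at most $\Lambda|I|\theta^{-\varepsilon}\,\mathbb E|W|/2$. The large side trees cost at most $\Lambda|I|\theta^{-\varepsilon}(m-\mathbb E|W|)$. Since $|W|>m/J$, the total is at most
$$K^\varepsilon\Big(1-\frac1{2J}\Big)+\frac1{8J}\le1-\frac1{8J}$$
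units.

The nonrecursive work is $O(|I|\log^3 n)$. It fits into the remaining $1/(8J)$ units once $c_0$ is large enough. This proves Theorem 4.1, given Lemma 4.4.

### 4.4 Threshold search

We now prove Lemma 4.4. Call a side tree *listed* if we hold a list of occurrences to be used for it. Initially, exactly the large side trees are listed.

**Forward passes.** A $\mathrm{match}$ operation scans each component and jumps over the interiors that it keeps. An operation for a listed tree uses binary search in its list. An operation for an unlisted tree $G$ uses doubling, at expected cost $O(\Lambda|G|^\beta)$ per removed position.

At most $\ell$ positions are removed in a pass. Apart from recursive calls, a pass therefore takes $O(\ell\log n)$ time. It also records the step at which each position is removed.

**Backward passes.** Given $i$ and a position $z\in X_i(x+\ell)$, we can compute
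$$\mathrm{key}(i,z)=\min\{y:z\in X_i(y)\}.$$
Start with the window $R=[z,z+1)$, and undo operations $i,i-1,\dots,1$ as follows.

- To undo $\mathrm{match}(v)$, extend $R$ to the span of the lowest node that has the label of $v$ and whose interior contains $R$.
- To undo $\mathrm{left}(G)$, extend $R$ leftwards to the start of the latest-starting occurrence of $G$ that ends before $R$.
- Undo $\mathrm{right}(G)$ symmetrically.

In each case, $R$ lies in the output of the operation exactly when the extended window lies in its input. Hence the key is the final right end of $R$.

The node needed for $\mathrm{match}$ is found by scanning leftwards from $R$. Each extension is paid for by the positions that it adds, and $R$ stays inside $[x,x+\ell)$. So a backward pass obeys the same cost bounds as a forward pass.

**The search.** First test $y=x+\ell$. If $\Pi$ holds, maintain points $lo<hi$ such that $\Pi$ fails for $X(lo)$ and holds for $X(hi)$. Initially $lo=x$ and $hi=x+\ell$.

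Class $j\ge0$ consists of the small side trees with sizes in $(\theta/2^{j+1},\theta/2^j]$. It has at most $2^{j+1}m/\theta$ members. We treat the classes in increasing order of $j$.

A pair $(i,z)$ is *open* if operation $i$ belongs to the current class and $z\in X_i(hi)\setminus X_i(lo)$. Its key then lies in $(lo,hi]$. The recorded removal steps let us count and uniformly sample open pairs in $O(\ell+m)=O(\ell)$ time.

While there are more than $\ell$ open pairs, sample one, compute its key $p$, and test $p-1$ and $p$. If $\Pi$ holds at $p-1$, set $hi=p-1$. If it fails at $p$, set $lo=p$. Otherwise the answer is $p$.

The pairs that remain open all have keys below $p$ or all have keys above $p$. With probability at least $1/2$, their number therefore shrinks by a constant factor. Class $j$ thus takes $O(j+\log(m/\theta))$ iterations in expectation.

When at most $\ell$ open pairs remain, define for each operation $i$ of the class
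$$Z_i=X_{i-1}(hi)\setminus X_i(lo).$$
Each position of $Z_i$ either forms an open pair with $i$ or is removed at step $i$ of the pass for $hi$. Hence $\sum_i|Z_i|\le2\ell$. Call $\mathrm{Occ}$ for the side tree of operation $i$ on the components of $Z_i$. For the rest of this search, treat this tree as listed and use *only these occurrences*, in both forward and backward passes.

This restriction changes no forward pass with $lo\le y\le hi$. Indeed, by induction on $i$, every occurrence that operation $i$ selects lies in $X_{i-1}(y)\setminus X_i(y)\subseteq Z_i$. The restricted operations are still monotone, and the backward rules invert them in the same way. Keys of open pairs lie in $(lo,hi]$, so they are still computed correctly.

After the last class, all side trees are listed. We finish by ordinary binary search, with no recursive calls.

**Cost.** Class $j$ remains unlisted for $O((j+1)^2\log(m/\theta))$ passes in expectation. Each such pass spends $O(\Lambda\ell(\theta/2^j)^\beta)$ expected time on it, and so does its final listing. Since $\beta\ge1/2$, the sum over $j$ is $O(\Lambda\ell\,\theta^\beta\log(m/\theta))$. For constant $m/\theta$ there are $O(\log^2 n)$ passes in expectation, which bounds the remaining work. ∎

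## 5 Our algorithm for tree edit distance

### 5.1 Main algorithm

Again let $m=|P|$, and assume $m\ge2$. Fix a parameter $1\le s<m$ and put $t=\lceil m/s\rceil$. A node of $P$ is *big* if its subtree has more than $s$ nodes. The maximal subtrees with at most $s$ nodes are *atoms*. At most $t$ big nodes have no big child.

For each atom $A$ we maintain a set of *marked* points, initially empty. The *model cost* of $A$ is
$$\tilde c(A,I)=\begin{cases}c(A,I)&\text{if all points of $I$ are marked for $A$,}\\ \min\{c(A,I),1\}&\text{otherwise.}\end{cases}$$
Extend $\tilde c$ by (1) and (2) to forests whose trees are atoms or have big roots. Then $\tilde c\le c$. Enlarging a window never increases $\tilde c$, and adding marks never decreases it.

A *solution* is a set of choices in these recurrences. It deletes or maps each big node and assigns a window to each atom. For every atom, we keep the tables of Lemma 3.1 on each maximal interval of its marked points.

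**Lemma 5.1.** *Given $q$ and these tables, we can decide whether $\tilde c(P,[1,2n+1))\le q$ in expected time $\tilde O(ns^\beta(t(q+1))^{O(1)})$. If the answer is no, we also obtain a set $\mathcal R$ of pairs (atom, point) with the following properties.*

1. *Each point belongs to at most $(q+1)^3$ pairs of $\mathcal R$.*
2. *Suppose that a solution of model cost $q+1$ gives an atom $A$ a window $I$ with $\tilde c(A,I)>0$. Then $(A,z)\in\mathcal R$ for every point $z$ of $I$.*

*Proof of Theorem 1.2 from Lemma 5.1.* Run rounds $q=0,1,2,\dots$. In round $q$, compute the tables and apply Lemma 5.1. On a yes, output $n-m+q$. On a no, mark the pairs in $\mathcal R$.

A no shows that the excess is larger than $q$. A yes in round $0$ gives a solution of true cost $0$.

Suppose that round $q$ says no and round $q+1$ says yes. Take a solution whose new model cost is at most $q+1$. Its old model cost was at least $q+1$, so both costs equal $q+1$. An atom of old cost $0$ has true cost $0$. By property 2, every other atom now has a fully marked window, so its new model cost is its true cost. The solution therefore has true cost $q+1$, and the output is correct.

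By property 1, round $q$ starts with $O(n(q+1)^4)$ marks. Its tables take $O(ns(q+1)^6)$ time. For some constant $a\ge 1$, the total time is thus
$$\tilde O\big(n\,(s+t^a s^{1-\varepsilon})\,(q+1)^{O(1)}\big),$$
where $q$ is the excess. Take $\kappa=\varepsilon/(a+1)$ and $s=\lfloor m^{1-\kappa}\rfloor$. Both terms in the parentheses are then $O(m^{1-\kappa})$. ∎

The rest of this section proves Lemma 5.1.

### 5.2 Sweeps

A *sweep* decides whether $\tilde c(F_0,I_0)\le q$. Here $F_0$ is either $P$ or the forest of children of a big node. The sweep holds a current forest $F$, initially $F_0$, and a collection of *frames*.

A frame $\tau$ consists of a window $[x_\tau,y_\tau)$, a budget $b_\tau$, and two forests $L_\tau$ and $R_\tau$, initially empty. Its *slack* on a subwindow is
$$\sigma_\tau([x,y))=b_\tau-\tilde c(L_\tau,[x_\tau,x))-\tilde c(R_\tau,[y,y_\tau)).$$
On other windows the slack is $-\infty$. Shrinking a window never decreases its slack. Write $\sigma_\tau(z)$ for $\sigma_\tau([z,z))$. A frame is *live* if $\sigma_\tau(z)\ge0$ for some point $z$.

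Frames are grouped into *generations*. The *rank* of a frame is its initial budget. At the start, for every $0\le d\le q/2$, there is one generation whose frames have window $I_0$ and ranks $0,\dots,q-2d$. Larger $d$ counts as older. Only one of these frames is needed for correctness. The others serve the analysis.

While $F$ is nonempty, apply the first rule that fits.

- **Peel.** If $F=A+F'$ for an atom $A$, append $A$ to every $L_\tau$ and continue with $F'$. Otherwise, if $F=F'+A$, prepend $A$ to every $R_\tau$ and continue with $F'$. *Report* $(A,z)$ whenever this step lowers a value $\sigma_\tau(z)$ that was nonnegative.
- **Split.** If $F$ has at least two trees, write $F=F_1+F_2$, where $F_1$ is the first tree. Branch into two copies of the sweep. One continues with $F_1$, after prepending $F_2$ to every $R_\tau$. The other continues with $F_2$, after appending $F_1$ to every $L_\tau$.
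- **Open.** Now $F=v(F')$. For $0\le j\le q$, say that a node $u$ *qualifies for $j$* if some frame has slack at least $j+\delta(v,u)$ on the span of $u$. Create a new generation. For each $j$ and each maximal node $u$ qualifying for $j$, it has a frame of rank $j$ with window $\mathsf{int}(u)$. Subtract $2$ from all older budgets and continue with $F'$.

Both parts of a split contain a big node. So the sweep has at most $t$ root-to-leaf branches, and every atom is peeled exactly once.

Let $\mathrm{out}(F,I)$ be the least model cost of $F_0$ in $I_0$ when the current forest $F$ is replaced by a free placeholder that occupies $I$. Thus
$$\tilde c(F_0,I_0)=\min_I\{\mathrm{out}(F,I)+\tilde c(F,I)\}.$$

**Lemma 5.2.** *At every stage and for every $j\ge0$, we have $\mathrm{out}(F,I)\le q-j$ if and only if some frame has slack at least $j$ on $I$.*

*Proof.* This holds initially. Peels and splits preserve it by (1). For an open step, use (2): the older frames describe the solutions that delete $v$, and the new frames describe those that map $v$. Restricting to maximal qualifying nodes loses nothing, since a larger interior only offers more room. ∎

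In particular, the answer is yes exactly when a live frame remains at the end of a branch. We let $\mathcal R$ be the set of pairs reported by the sweep for $P$ on $[1,2n+1)$.

*Proof of property 2.* By symmetry, suppose that $A$ is peeled from $F=A+F'$. Let the solution give $A$ the window $[x,y)$ and $F'$ the window $[y,y')$. Since $\tilde c(A,[x,y))\ge1$, Lemma 5.2 yields a frame $\tau$ with
$$\sigma_\tau([x,y'))\ge\tilde c(F',[y,y'))\ge0.$$
For $x\le z\le y$ we therefore have $\sigma_\tau(z)\ge0$.

If the peel did not lower $\sigma_\tau(z)$, it would not change $\tilde c(L_\tau,[x_\tau,z))$. The new slack on $[z,y')$ would then be at least $\tilde c(F',[y,y'))\ge\tilde c(F',[z,y'))$. By Lemma 5.2 this gives a solution of cost at most $q$, contrary to the answer no. So $(A,z)$ is reported. ∎

### 5.3 A potential function

Define the *mass* at a point $z$ to be
$$M(z)=\sum_\tau\max\{0,\sigma_\tau(z)+1\}.$$
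Initially $M(z)\le(q+1)^3$.

**Lemma 5.3.** *For every point $z$, the following hold.*

1. *Along a branch, $M(z)$ never increases. It strictly decreases at a peel that reports $z$.*
2. *At an open step, suppose that some frame has $\sigma_\tau(z)\ge j\ge 0$, but $z$ lies in no new frame of rank $j$. Then $M(z)$ strictly decreases.*
3. *If the answer of the sweep is no, then the masses at $z$ just after a split sum to at most the mass just before it.*

*Proof.* Adding trees to $L_\tau$ or $R_\tau$ cannot increase any slack. This proves part 1 for peels and splits.

For part 3, fix a frame whose window contains $z$. Let $\sigma$ be its slack at $z$ before the split, and let $\sigma_1,\sigma_2\le\sigma$ be its slacks in the two branches. If we added $F_1$ on the left and $F_2$ on the right simultaneously, the slack at $z$ would be $\sigma_1+\sigma_2-\sigma$. This is at most $-1$, because the answer is no. Hence $(\sigma_1+1)+(\sigma_2+1)\le\sigma+1$, and the same inequality holds for the positive parts.

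It remains to analyze an open step. We use two facts about a frame $\tau$ with $\sigma_\tau(z)=b$.

*(a) If $b\ge1$, its generation contains a frame of rank one less with slack at least $b-1$ at $z$.* A node qualifying for $j$ also qualifies for $j-1$. So some frame of the next lower rank has a window containing that of $\tau$, and it has the same two forests. For the initial generations the claim is immediate.

*(b) If $b\ge2$, an older generation contains a frame with slack at least $b-2$ at $z$.* For the initial generations this holds by construction. Otherwise, let $\tau$ have rank $j$ and window $\mathsf{int}(u)$, and let $\tau'$ be a frame that made $u$ qualify. Then $\tau'$ had slack at least $j$ on the span of $u$. It lost $2$ when $\tau$ was created, and it has since received the same trees and the same budget reductions as $\tau$. Placing these trees as $\tau$ does proves the claim.

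Let $H=1+\max_\tau\sigma_\tau(z)$ just before the open step. If $H\le0$, there is no mass at $z$ before or after the step. Assume $H\ge1$.

By (b), there are distinct generations, indexed by the integers $d\ge0$ with $H-2d\ge1$, where the $d$-th has a frame of slack at least $H-2d-1$ at $z$. By (a), that generation has distinct frames that contribute at least $1,2,\dots,H-2d$ to the mass. A frame contributing $h$ loses $\min(h,2)$ when its budget is reduced. The total loss is therefore at least
$$\sum_{d\ge0:\ H-2d\ge1}\big(2(H-2d)-1\big)=H+(H-1)+\dots+1.$$

New frames of equal rank come from disjoint nodes, so at most one of each rank contains $z$. A new frame containing $z$ has rank $j\le H-1$ and contributes $j+1$. The total gain is thus at most $1+2+\dots+H$, which proves part 1. Under the hypothesis of part 2, one term of this sum is missing. ∎

Property 1 of Lemma 5.1 follows. Each atom reported with $z$ uses up a unit of mass at $z$, and neither opens nor splits create mass.

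### 5.4 Implementation

We show that a sweep takes expected time $\tilde O((|I_0|+1)s^\beta(t(q+1))^{O(1)})$, given certain precomputed values.

**Precomputed values.** Call a big node *special* if it lies between $1$ and $q+1$ levels below a node with at least two big children. There are $O(t(q+1))$ special nodes.

For each special node $v$ with child forest $F$, we store $\min\{q+1,\tilde c(F,\mathsf{int}(u))\}$ for every node $u$ of $T$. Using suffix minima, we can then find in constant time the earliest end of a node that starts at or after a given point and onto which $v$ can be mapped at a given total cost. We store the mirrored information as well.

**Representing frames.** For $0\le i\le q$, a frame stores the least point $x_i$ with $\tilde c(L_\tau,[x_\tau,x_i))\le i$ and the greatest point $y_i$ with $\tilde c(R_\tau,[y_i,y_\tau))\le i$. Missing values are $+\infty$ and $-\infty$, respectively. The windows of slack at least $j$ are the subwindows of the $[x_i,y_k)$ with $i+k\le b_\tau-j$.

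A value $x_i$ is *useless* if $i>b_\tau$ or $x_i>y_{b_\tau-i}$. Every value later derived from it is useless too. For a useless value we may therefore store any upper bound, keeping $x_0\ge x_1\ge\cdots$. We treat the $y_i$ symmetrically.

We discard frames that are not live, and we stop a branch when none remain. A frame survives at most $q/2$ open steps. Hence every point lies in the windows of only $O((q+1)^2)$ live frames.

**Peels.** Let $\tilde N(A,x,e)$ be the least $y$ with $\tilde c(A,[x,y))\le e$. Appending $A$ replaces $x_i$ by
$$x_i'=\min_{0\le e\le i}\tilde N(A,x_{i-e},e).$$

For $e\ge1$, the value $\tilde N(A,x,e)$ is the smaller of the first unmarked point at or after $x$ and an entry in the table of the marked interval containing $x$. It takes $O(\log n)$ time to find.

For $e=0$, we look for an exact occurrence by doubling, using Theorem 4.1. We go no further than $y_{b_\tau-i}$ or the best value obtained with $e\ge1$. This costs $\tilde O(s^\beta)$ expected time per point passed. The points passed are those from $x_i$ to $\min(x_i'-1,y_{b_\tau-i})$. Over all $i$, these are exactly the points that this frame reports.

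Every live frame reports at least one point. To see this, take the leftmost point $z$ that maximizes $\sigma_\tau(z)$. Every earlier point has strictly larger left cost, and $A$ has positive cost in an empty window. So the peel lowers $\sigma_\tau(z)$.

All work in a peel can therefore be charged to decreases of mass, at $\tilde O(s^\beta(q+1)^{O(1)})$ per unit. Right peels are symmetric.

**Opens.** Sort the $O((q+1)^2)$ windows $[x_i,y_k)$ of each live frame. For each $j$, scan from left to right the points at which some frame has slack at least $j$. At a point $\mathsf l(u)$ with $u$ qualifying for $j$, record $u$ and jump to $\mathsf r(u)$. This finds exactly the maximal qualifying nodes.

No visited point lies in a new frame of rank $j$. By Lemma 5.3(2), its mass decreases. This pays for the scan and for the creation of each new frame, including that frame's share of the sorting in its $O(q+1)$ later open steps.

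Along one branch, the mass decreases by at most $(q+1)^3$ at each point. There are at most $t$ branches, so peels and opens meet the claimed bound.

**Splits.** There are fewer than $t$ splits. In each, we must append a forest to every live frame, or symmetrically prepend one. We process its trees in order, using the peel formula for atoms, with searches confined to the frame's window.

For a tree $v(F)$ with a big root, we take the entrywise minimum of the two alternatives in (2). Mapping $v$ uses the precomputed values. Deleting $v$ shifts the array $(x_i)$ by two indices and processes $F$ recursively. After more than $q/2$ nested deletions the array is entirely infinite, so only special big nodes are visited.

The atoms encountered form $O(t(q+1))$ runs of consecutive siblings. Within a run no $x_i$ decreases, and the finite entry of least index strictly increases at every atom. We skip the rest of a run once all entries are infinite. A run therefore costs $\tilde O(s^\beta(q+1)^{O(1)})$ per point of the frame's window. Each point lies in $O((q+1)^2)$ live windows, so splits also meet the claimed bound.

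**Computing the precomputed values.** Process the special nodes from the bottom up. A sweep for the child forest $F$ of $v$ uses only special nodes strictly below $v$.

The value $\tilde c(F,\mathsf{int}(u))$ never increases as $u$ moves towards the root of $T$. Decompose $T$ into heavy paths. On each path and for each threshold $j\le q$, locate the change by binary search, with one sweep per test. The subtrees at the tops of the heavy paths have total size $O(n\log n)$.

All these sweeps, together with the final sweep for $P$, take expected time $\tilde O(ns^\beta(t(q+1))^{O(1)})$. This completes the proof of Lemma 5.1 and of Theorem 1.2. ∎

## 6 Potential speed-ups and future work

### 6.1 Potential speed-ups

We have not optimized any constant. In Section 4, only one subtree per call is evaluated lazily, and treating several at once might give a much larger saving. Theorem 1.3 suggests that the right exponent is well below $2$.

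Section 5 uses the inclusion algorithm only as a black box for $\mathrm{Occ}$. Any improvement to Theorem 4.1 therefore improves Theorem 1.2.

### 6.2 Future work

Is there a deterministic truly subquadratic algorithm for tree inclusion with arbitrary degrees? Is near-linear time possible, and if so, can excess $q$ be handled in $n^{1+o(1)}(q+1)^{O(1)}$ time?

It would also be interesting to know whether the potential function of Section 5.3 helps when both trees need many deletions. Mao's question on bounded tree edit distance lies in that regime.
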